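\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,booktabs,hyperref}

\newcommand{\real}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\Gnd}{{\mathcal G}_{n,d}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\pE}{\widetilde{\mathbf E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Certifying isoperimetric numbers of random regular graphs]
{Sum-of-squares lower bounds for the isoperimetric numbers of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
First moment arguments show that random $d$-regular graphs expand better than their eigenvalues guarantee. We prove that sum-of-squares proofs of constant degree, however large, cannot close this gap. The best bound that they give for the edge isoperimetric number is $d/2-\sqrt{d-1}+O(d^{-1/2})$, with no error term when $d-1$ is an odd square. For the vertex isoperimetric number it is $1-8/d+O(d^{-9/8})$. For small sets they cannot certify vertex expansion above $d/2$, although the truth is $d-2$. These results come from one theorem, valid for every fixed $d\ge3$: constant degree sums of squares cannot rule out the local statistics of any process on the $d$-regular tree whose cumulants decay at the Kesten--Stigum rate.
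\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A random regular graph can be shown to expand in two quite different ways. One is to count sets with small boundary, as Bollob\'as~\cite{Bol88} did for edge boundaries and Kolesnik and Wormald~\cite{KW14} did for vertex boundaries. The other is to compute the second eigenvalue. Counting gives the better bounds, but only the eigenvalue gives a proof, checkable in polynomial time, that the graph actually drawn is an expander. Can a stronger efficient method recover what is lost? We answer this question for the sum-of-squares hierarchy, the standard common strengthening of spectral, linear and semidefinite programming methods. At every constant degree, it does essentially no better than eigenvalues.

Let $G=(V,E)$ have $n$ vertices. For $U\subseteq V$, write $\partial_EU$ for the set of edges from $U$ to $V\setminus U$, and $\partial_VU$ for the set of their ends outside $U$. For $0<u\le1/2$ put
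\[
i_{E,u}(G)=\min_{1\le|U|\le un}\frac{|\partial_EU|}{|U|},\qquad
i_{V,u}(G)=\min_{1\le|U|\le un}\frac{|\partial_VU|}{|U|}.
\]
Let $\Gnd$ be a uniformly random simple $d$-regular graph on $n$ vertices. The degree $d\ge3$ is fixed while $n\to\infty$, and a.a.s.\ means with probability tending to~$1$. As in~\cite{KW14}, let $i_{E,u}(d)$ and $i_{V,u}(d)$ be the suprema of the lower bounds that hold a.a.s.\ in $\Gnd$, and omit $u$ when $u=1/2$. Counting gives
\begin{equation}\label{counting}
\begin{gathered}
i_E(d)\ge d/2-\sqrt{d\log2},\qquad i_V(d)\ge1-2/d+O((\log d)/d^2),\\
\lim_{u\to0}i_{V,u}(d)=\lim_{u\to0}i_{E,u}(d)=d-2,
\end{gathered}
\end{equation}
the first line being for large $d$; see~\cite{Bol88,KW14,HLW}.

Identify $U$ with its indicator $x\in\{0,1\}^V$, and functions of $x$ with multilinear polynomials. A \emph{refutation of degree $D$} of a system $g_1\ge0,\dots,g_k\ge0$ is an identity
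\begin{equation}\label{refute}
-1=\sum_{I\subseteq\{1,\dots,k\}}s_I(x)\prod_{i\in I}g_i(x)\qquad(x\in\{0,1\}^V),
\end{equation}
where each $s_I$ is a sum of squares of polynomials of degree at most $D$. A \emph{certificate of degree $D$} for $i_{E,u}(G)>\ell$ is such a refutation of
\begin{equation}\label{system}
un-|U|\ge0,\qquad |U|-1\ge0,\qquad \ell|U|-|\partial_EU|\ge0.
\end{equation}
Certificates for $i_{V,u}(G)>\ell$ use $|\partial_VU|$ instead, which has degree at most $d+1$. The search for a certificate is a semidefinite program of size $n^{O(D+d)}$. Define the \emph{certifiable isoperimetric number}
\[
c_{E,u}(d)=\sup_D\,\sup\{\ell: i_{E,u}(\Gnd)>\ell\mbox{ a.a.s.\ has a certificate of degree }D\},
\]
and define $c_{V,u}(d)$, $c_E(d)$ and $c_V(d)$ likewise. All our upper bounds on these numbers hold in a stronger form: above the bound, for every $D$, there is a.a.s.\ no certificate.

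Section~\ref{s:history} reviews earlier work, and Section~\ref{s:models} sets up the random graph model and some algebra of cumulants.

Section~\ref{s:tree} concerns the $d$-regular tree $T$, with root $o$. Throughout, $q=\sqrt{d-1}$. For a finite nonempty set $S$ of vertices of $T$, let $\tau(S)$ be the number of edges in the smallest subtree containing $S$. A \emph{process} is an automorphism invariant probability measure $\mu$ on $\{0,1\}^T$. Write $\kappa_\mu(S)$ for the joint cumulant of $(x_v)_{v\in S}$. We call $\mu$ \emph{quiet} if for every $k$ and every $\lambda>1/q$ there is a constant $C$ with
\begin{equation}\label{quiet}
|\kappa_\mu(S)|\le C\lambda^{\tau(S)}\qquad(1\le|S|\le k).
\end{equation}
The rate $1/q$ is the Kesten--Stigum threshold.

A \emph{local function} is a function $h$ on $\{0,1\}^T$ that depends on finitely many coordinates and is invariant under the automorphisms fixing $o$. For a vertex $v$ of a $d$-regular graph $G$, put $h_v(x)=h(x\circ\phi)$, where $\phi:T\to G$ is any locally bijective homomorphism with $\phi(o)=v$. Each of $|U|$, $|\partial_EU|$ and $|\partial_VU|$ has the form $\sum_vh_v$. Our main result, proved in Section~\ref{s:main}, says that constant degree proofs cannot exclude anything that a quiet process does on average.

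\begin{thm}\label{t:main}
Let $d\ge3$, let $\mu$ be quiet, and let $h_1,\dots,h_k$ be local functions with $\E_\mu h_i>0$. For any fixed $D$ and $t_1,\dots,t_k\in\real$, the system
\[
\sum_{v\in V}h_{i,v}(x)-t_i\ge0\qquad(1\le i\le k)
\]
on $\Gnd$ a.a.s.\ has no refutation of degree $D$.
\end{thm}

In Section~\ref{s:iso} we deduce three theorems, to be compared with the three parts of~\eqref{counting}.

\begin{thm}\label{t:edge}
For every $d\ge3$,
\[
d/2-\sqrt{d-1}\le c_E(d)\le\big\lceil d/2-\sqrt{d-1}\,\big\rceil .
\]
As $d\to\infty$, $c_E(d)=d/2-\sqrt{d-1}+O(d^{-1/2})$.
\end{thm}

Thus the eigenvalue bound is exactly the limit of the whole hierarchy for $d=10,26,50,\dots$. Table~\ref{table} gives some values.

\begin{thm}\label{t:vertex}
As $d\to\infty$,
\[
c_V(d)=1-8/d+O(d^{-9/8}).
\]
\end{thm}

In particular, the improvement of $8/d$ to $2/d$ obtained in~\cite{KW14} has no certificate of constant degree. For small sets there is a gap in every degree $d$.

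\begin{thm}\label{t:small}
Let $e_d=\min\{d-1-\lfloor\sqrt{d-1}\rfloor,\ d(d-2)/(d+2)\}$. For every $d\ge3$ and $0<u\le1/2$,
\[
c_{E,u}(d)\le e_d<d-2,\qquad c_{V,u}(d)\le\min\{d/2,e_d\}.
\]
\end{thm}

Section~\ref{s:note} gives the corresponding results for maximum cuts and independent sets, and says what remains open.

\section{Background}\label{s:history}

Friedman~\cite{Fri08} proved that for every $\eps>0$, a.a.s.\ all nontrivial adjacency eigenvalues of $\Gnd$ have modulus at most $2q+\eps$. With the inequalities of Alon and Milman~\cite{AM85} and Tanner~\cite{Tan84}, this gives the lower bounds in Theorems~\ref{t:edge} and~\ref{t:vertex}. Kahale~\cite{Kah95} showed that in such graphs a small set $U$ has at least about $d|U|/2$ neighbours, counting those in $U$, and induces average degree at most about $1+q$. He also showed that the factor $d/2$ cannot be improved from the second eigenvalue alone. Theorem~\ref{t:small} places the same barrier in front of all constant degree sums of squares. For the true isoperimetric numbers, see also Dembo, Montanari and Sen~\cite{DMS17} on bisections for large $d$, and Manurangsi~\cite{Man26} on small even $d$.

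Earlier sum-of-squares lower bounds for sparse random graphs either concern the first levels of the hierarchy or lose a factor. (In this paragraph degree has its usual meaning, about twice our $D$.) Montanari and Sen~\cite{MS16} treated degree two. Mohanty, Raghavendra and Xu~\cite{MRX20} reached degree four for the maximum cut of $\Gnd$, with a bound that is sharp as $d\to\infty$. For independent sets, higher degrees were treated in~\cite{JPRTX21} for average degree at least polylogarithmic, by Kothari, Potechin and Xu~\cite{KPX24} for large constant average degree, and by Xu~\cite{Xu25} for regular graphs. These bounds miss the spectral value by a factor that grows with the degree of the proof. For the dense Sherrington--Kirkpatrick model, a sharp bound at high degree is due to Ghosh, Jeronimo, Jones, Potechin and Rajendran~\cite{GJJPR20}. We know of no earlier bound of this kind that reaches the spectral value at all constant degrees on $\Gnd$.

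That the spectral values should be the limit of efficient certification was predicted by the method of quiet planting. Bandeira, Banks, Kunisky, Moore and Wein~\cite{BBKMW21} planted equitable partitions. Kunisky and Yu~\cite{KY24} conjectured that noisy random lifts of Ramanujan graphs cannot be efficiently distinguished from $\Gnd$, and deduced conditional hardness results, including ones for small set expansion. Their evidence came from the local statistics hierarchy of~\cite{BMR21}, at degree two in the variables $x$. The processes we use in Section~\ref{s:iso} are of the kind introduced in these papers. What is new here is the unconditional Theorem~\ref{t:main}.

Most high degree lower bounds use pseudo-calibration~\cite{BHKKMP19} and norm bounds for graph matrices. We argue differently. We truncate the cumulants of a process on $T$ and copy them to the graph. The resulting moment matrix acts on sets of at most $D$ vertices, and resembles a system of $D$ particles with short range interactions. We split these sets into distant clusters, an idea borrowed from the geometric theory of many-body Schr\"odinger operators~\cite{Sim77}. A single cluster is handled by the strong convergence theorem of Bordenave and Collins~\cite{BC19}, which was applied to degree two programs in~\cite{MOSW22}. That theorem leaves out the constant vectors, and we deal with them by a small random perturbation of the cumulants.

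\section{Model for analysis}\label{s:models}

For even $d$ let $\Gamma$ be the free group on $d/2$ generators, and for odd $d$ the free product of $d$ groups of order two. Identify $T$ with the Cayley graph of $\Gamma$, with edges $\{g,gs\}$ and with $o$ the identity. Left translations are automorphisms. Let $\Gamma$ act on the right of $V=\{1,\dots,n\}$, the generators acting as independent uniform permutations if $d$ is even, and as independent uniform perfect matchings if $d$ is odd. This gives a $d$-regular multigraph $G$ with edges $\{v,vs\}$, and maps $\phi_v:T\to G$, $g\mapsto vg$.

Any graph property that holds a.a.s.\ for $G$ holds a.a.s.\ for $\Gnd$; see \cite[Section~4]{Wor99} and~\cite{GJKW02}. So we may work with $G$. Its expected number of cycles of each fixed length is bounded. The only other fact we need about it is strong convergence, in its usual form with matrix coefficients.

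\begin{thm}[Bordenave and Collins~\cite{BC19}]\label{t:BC}
Let $a$ be a finitely supported function from $\Gamma$ to the real $k\times k$ matrices. For $F:V\to\real^k$ put $(A_nF)(v)=\sum_ga(g)F(vg)$, and define $A_\infty$ on $\ell^2(\Gamma;\real^k)$ by the same formula. Then the norm of $A_n$ on the subspace $\{F:\sum_vF(v)=0\}$ converges in probability to $\|A_\infty\|$.
\end{thm}

If $A_\infty$ is positive semidefinite, we may apply this to $\|A_\infty\|I-A_\infty$. It follows that for each $\eps>0$, a.a.s.\ $A_n\ge-\eps I$ on the same subspace.

We next build linear functionals from prescribed cumulants. Let $\kappa$ be any real function on the finite nonempty subsets of a set $W$. Put $x_S=\prod_{v\in S}x_v$ and $\nabla_S=\prod_{v\in S}\partial/\partial x_v$. For a multilinear polynomial $p$ define
\begin{equation}\label{Ldef}
L_\kappa(p)=\Big(\exp\Big(\sum_B\kappa(B)\nabla_B\Big)p\Big)(0).
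\end{equation}
Thus $L_\kappa(1)=1$, and $L_\kappa(x_S)$ is the sum of $\prod_B\kappa(B)$ over the partitions of $S$ into blocks $B$. Products are always reduced by $x_v^2=x_v$ before $L_\kappa$ is applied. If $\kappa=\kappa_\mu$ then $L_\kappa=\E_\mu$.

Consider the formal power series $\Phi(t)=\log L_\kappa(\exp\sum_vt_vx_v)$. For a list $v_1,\dots,v_k$, possibly with repetitions, let $\kappa[v_1,\dots,v_k]$ be the derivative of $\Phi$ at $0$ with respect to $t_{v_1},\dots,t_{v_k}$. For distinct vertices this is $\kappa(\{v_1,\dots,v_k\})$.

\begin{lem}\label{l:repeat}
Let $S=\{v_1,\dots,v_k\}$. Then $\kappa[v_1,\dots,v_k]$ is a polynomial in the numbers $\kappa(B)$, $B\subseteq S$, and this polynomial depends only on the pattern of repetitions. If $|S|\ge2$, the sets $B$ in each of its monomials form a connected hypergraph with vertex set $S$.
\end{lem}

\begin{proof}
The first assertion is clear from the definitions. Split $S$ into two nonempty parts, and set $\kappa(B)=0$ for all $B$ meeting both. Then $L_\kappa$ factorizes over the two parts, so $\Phi$, restricted to the variables in $S$, is a sum of two series in disjoint sets of variables. The mixed derivative therefore vanishes, whatever the other values of $\kappa$. Hence every monomial contains a set meeting both parts.
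\end{proof}

For a multilinear polynomial $p$ put
\[
\psi_p(S)=L_\kappa(\nabla_Sp).
\]
This is the coefficient of $x_S$ in $p$ plus a combination of coefficients of proper supersets. So $p\mapsto\psi_p$ is a bijection from polynomials of degree at most $D$ to finitely supported functions on sets of size at most $D$. For finite sets $S_1,\dots,S_r$ let
\begin{equation}\label{Mdef}
M_\kappa(S_1,\dots,S_r)=\sum_{\mathcal P}\prod_{Q\in\mathcal P}\kappa[Q].
\end{equation}
Here $\mathcal P$ runs over the partitions of the disjoint union $S_1\sqcup\dots\sqcup S_r$ in which every block meets at least two of the $r$ parts, and a block is read as a list of vertices. The next lemma is the classical diagram formula for Appell polynomials~\cite{GS86}.

\begin{lem}\label{l:diagram}
For multilinear $p_1,\dots,p_r$,
\[
L_\kappa(p_1\cdots p_r)=\sum_{S_1,\dots,S_r}M_\kappa(S_1,\dots,S_r)\prod_i\psi_{p_i}(S_i).
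\]
In particular $L_\kappa(p^2)=\ip{\psi_p}{M_\kappa\psi_p}$, where $M_\kappa$ is the matrix given by $r=2$.
\end{lem}

\begin{proof}
Use commuting formal variables with $t_{i,v}^2=0$, and take
\[
p_i=\prod_v(1+t_{i,v}x_v)=\exp\sum_vt_{i,v}x_v.
\]
Then $\psi_{p_i}(S)=e^{\Phi(t_i)}\prod_{v\in S}t_{i,v}$. By the exponential formula, the generating function of~\eqref{Mdef} is $\exp(\Phi(\sum_it_i)-\sum_i\Phi(t_i))$. So both sides equal $\exp\Phi(\sum_it_i)$. Comparing coefficients proves the formula for monomials, and hence in general.
\end{proof}

\section{Quiet processes on the tree}\label{s:tree}

We begin with a supply of examples. Let $A$ be an irreducible matrix of nonnegative integers with row sums $d$, indexed by a finite set of \emph{types}. Suppose that $\pi_iA_{ij}=\pi_jA_{ji}$ for a positive probability vector $\pi$. We call $A$ a \emph{Ramanujan matrix} if its eigenvalues other than $d$ lie in $[-2q,2q]$.

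Give $o$ a type with law $\pi$. Working outwards, assign types to the children of each vertex uniformly, subject to the rule that a vertex of type $i$ has $A_{ij}$ neighbours of type $j$. This labelling is automorphism invariant. Indeed, consider a finite subtree whose internal vertices include $o$ and have degree $d$. The probability of an admissible labelling has a factor $\pi_i\prod_jA_{ij}!/d!$ for each internal vertex of type $i$, and a factor $d/(\pi_iA_{ij})$ for each edge joining internal vertices of types $i$ and $j$. This expression does not involve the root.

\begin{lem}\label{l:equitable}
If $A$ is a Ramanujan matrix, then the indicator of the vertices with types in any given set is a quiet process.
\end{lem}

\begin{proof}
The \emph{state} of a directed edge is the pair of types of its ends. Along a path the states form a Markov chain, with transition probabilities
\[
H\big((i,j),(j,l)\big)=(A_{jl}-{\mathbf 1}_{l=i})/(d-1).
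\]
Its eigenvalues are found by the usual Ihara--Bass calculation. Suppose $(d-1)Hf=tf$ with $f\ne0$ and $|t|>q$, and put $F(j)=\sum_lA_{jl}f(j,l)$. Then $tf(i,j)=F(j)-f(j,i)$, so
\[
(t^2-1)f(i,j)=tF(j)-F(i).
\]
Thus $F\ne0$. Multiplying by $A_{ij}$ and summing over $j$ gives $AF=(t+q^2/t)F$. As $|t|>q$, the number $t+q^2/t$ is not in $[-2q,2q]$, so it equals $d$. Hence $t=d-1$, and $F$ and $f$ are constant. Since $H$ is stochastic, it follows that
\begin{equation}\label{Hpower}
H^m=\Pi+O(\lambda^m)\qquad\mbox{for each }\lambda\in(1/q,1),
\end{equation}
where $\Pi$ is a stochastic matrix with identical rows.

Let $2\le|S|\le k$, and root the subtree spanned by $S$ at a point of $S$. The points of $S$ and the branch vertices cut it into $r\le2k$ paths, of lengths $m_1,\dots,m_r$ with sum $\tau(S)$. The types on $S$ can be generated from the root as follows. At each cutting vertex, draw the states of the outgoing edges, given the state of the incoming edge if there is one. Along the $i$th path, pass from the state of the first edge to that of the last by $H^{m_i-1}$.

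Replace this last matrix by $\Pi+z_i(H^{m_i-1}-\Pi)$, where $z_i\in{\mathbb C}$. Its rows still sum to $1$, and the cumulant of $S$ becomes a polynomial $f(z_1,\dots,z_r)$. If $z_i=0$, the moments factorize over the two sides of the $i$th path. Both sides meet $S$, so $f=0$. Thus $z_1\cdots z_r$ divides $f$. By~\eqref{Hpower}, $|f|\le C$ on the polydisc $|z_i|\le\lambda^{-m_i}$, where $C$ depends only on $A$, $k$ and $\lambda$. The maximum principle for $f/(z_1\cdots z_r)$ gives $|f(1,\dots,1)|\le C\lambda^{\tau(S)}$.
\end{proof}

Suppose that each coordinate of a process is independently resampled, with probability $\eps$, from a fixed law on $\{0,1\}$. The multilinear moments of the result are those of $((1-\eps)x_v+\mbox{constant})_v$. So for $|S|\ge2$ the cumulant of $S$ is multiplied by $(1-\eps)^{|S|}$, and bounds of the form~\eqref{quiet} are preserved. In particular, \emph{thinning} a quiet process, by turning ones into zeros independently with a fixed probability, leaves it quiet.

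The following estimate is where the rate $1/q$ enters.

\begin{lem}\label{l:kernel}
For $0<\lambda<1/q$ and $a,b\ge1$, the matrix with entries $\lambda^{\tau(\{u_1,\dots,u_a,v_1,\dots,v_b\})}$ is a bounded operator from $\ell^2(T^b)$ to $\ell^2(T^a)$.
\end{lem}

\begin{proof}
Adding a point $w$ to $S$ increases $\tau$ by the distance from $w$ to the subtree spanned by $S$. So for $0<s<s'<1/(d-1)$,
\[
\sum_ws^{\tau(S\cup\{w\})}\le C(\tau(S)+1)s^{\tau(S)}\le C'(s')^{\tau(S)}.
\]
Apply this $a+b-2$ times, starting from $s=\lambda^2$. It shows that the block of the matrix with given $u_1$ and $v_1$ has Hilbert--Schmidt norm $O(\rho^{\dist(u_1,v_1)})$, for some $\rho<1/q$. It remains to bound the matrix $\rho^{\dist(u,v)}$. Fix an end of $T$, and let $w>0$ be a function that is multiplied by $q$ at each step towards it. At most $q^{2j}$ vertices are reached from $u$ by $i$ steps towards the end and then $j$ steps away. Hence
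\[
\sum_v\rho^{\dist(u,v)}w(v)\le w(u)\sum_{i,j\ge0}(\rho q)^{i+j},
\]
and Schur's test applies.
\end{proof}

We can now replace a quiet process by a strictly positive functional of finite range.

\begin{prop}\label{p:tree}
Let $\mu$ be quiet, and let $h_1,\dots,h_k$ be local functions with $\E_\mu h_i>0$, each depending on at most $D$ coordinates. There are $R\ge1$, $c\in(0,1]$ and an automorphism invariant function $\kappa$ on the finite nonempty subsets of $T$ such that
\begin{itemize}
\item[(a)] $\kappa(B)=0$ if $B$ has more than $2D$ points or diameter greater than $R$;
\item[(b)] each $h_i$ depends only on the ball of radius $R$ about $o$, and $L_\kappa(h_i)>0$;
\item[(c)] $\ip\psi{M_\kappa\psi}\ge2c\|\psi\|^2$ for all finitely supported $\psi$ on sets of size at most $D$.
\end{itemize}
\end{prop}

\begin{proof}
Delete each edge of $T$ independently with probability $\eps$, and label each remaining component by an independent sample of $\mu$. Let $I_B$ indicate that the subtree spanned by $B$ survives. Given the deletions, the cumulant of $B$ is $\kappa_\mu(B)I_B$. By the law of total cumulance~\cite{Bri69}, the unconditional cumulant of $S$ is
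\[
\sum_{\{B_1,\dots,B_r\}}\operatorname{cum}(I_{B_1},\dots,I_{B_r})\prod_j\kappa_\mu(B_j),
\]
summed over the partitions of $S$. If the union of the subtrees spanned by the $B_j$ is disconnected, the term vanishes by independence. Otherwise this union has at least $\tau(S)$ edges. Expanding the cumulant of the indicators in moments then bounds it by $O((1-\eps)^{\tau(S)})$, while the product is $O(\lambda_0^{\tau(S)})$ for any $\lambda_0\in(1/q,1)$. So the new process satisfies~\eqref{quiet} for some $\lambda<1/q$.

Next resample each coordinate uniformly with probability $\eps$, and call the result $\nu$. It satisfies~\eqref{quiet} with the same $\lambda$. Fix $\eps>0$ so small that $\E_\nu h_i>0$ for all $i$. Given the configuration $y$ before resampling, the coordinates are independent, with variances at least $\eps/4$. Expanding a polynomial $p$ of degree at most $D$ about their means gives
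\[
\E(p^2\mid y)\ge(\eps/4)^D\sum_S\E(\nabla_Sp\mid y)^2.
\]
Put $4c=(\eps/4)^D$. By Jensen's inequality and Lemma~\ref{l:diagram}, $M_{\kappa_\nu}\ge4cI$ on sets of size at most $D$.

Let $\kappa$ agree with $\kappa_\nu$ except where (a) requires it to vanish. Then (b) holds for large $R$. Consider a list $Q$ of at most $2D$ vertices, with underlying set $S$. For a connected hypergraph on $S$ we have $\sum_B\tau(B)\ge\tau(S)$. So by Lemma~\ref{l:repeat}, both $\kappa[Q]$ and $\kappa_\nu[Q]$ are $O(\lambda^{\tau(S)})$, uniformly in $R$. They are equal if $\tau(S)\le R$. Choose $\lambda_1\in(\lambda,1/q)$. Then~\eqref{Mdef} gives
\[
|M_\kappa(S,S')-M_{\kappa_\nu}(S,S')|\le C(\lambda/\lambda_1)^R\sum_{\mathcal P}\prod_{Q\in\mathcal P}\lambda_1^{\tau(Q)},
\]
with $C$ independent of $R$. Fix an ordering of each set. For given $|S|$ and $|S'|$, the sum on the right is a submatrix of a finite sum of tensor products of the matrices in Lemma~\ref{l:kernel}, with coordinates permuted. This uses the fact that every block meets both $S$ and $S'$. Hence $\|M_\kappa-M_{\kappa_\nu}\|\to0$ as $R\to\infty$, and (c) holds for large $R$.
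\end{proof}

\section{Lower bounds for sums of squares}\label{s:main}

Fix $D$, $R$, $c$ and $\kappa$ as in Proposition~\ref{p:tree}, and put $K=2DR$. Let $J\ge D^2$ be a large integer, to be chosen below, and put $r=10DJK$. Let $W$ be the set of $v\in V$ for which $\phi_v$ is an isometry on the ball of radius $r$ about $o$. Since $G$ has few short cycles, a.a.s.\ $|V\setminus W|\le\log n$.

A \emph{shape} is a class of finite nonempty subsets of $T$ under left translation. Let $C\subseteq W$ have diameter at most $r$, and let $v\in C$. Then $C=vB$ for a unique subset $B$ of the ball of radius $r$. Another choice of $v$ replaces $B$ by $g^{-1}B$ for some $g\in B$. So $C$ has a well defined shape $\alpha$, and we write $C\sim\alpha$. Each shape has at most $n$ such copies in $W$.

Copy $\kappa$ to $W$: put $\kappa_0(C)=\kappa(B)$ if $C$ has diameter at most $R$, and $\kappa_0(C)=0$ otherwise. Let $M=M_{\kappa_0}$, acting on functions on the subsets of $W$ of size at most $D$. Such functions are taken to vanish on larger sets. By Lemma~\ref{l:repeat}, every block in a nonzero term of $M(S,S')$ has diameter at most $K$. In particular, if $M(S,S')\ne0$, each point of either set is within distance $K$ of the other set. So the absolute row sums of $M$, and those of $M_\kappa$ on the tree, are at most a constant $\Lambda$. It is important that $\Lambda$, and the constants $\Lambda_1,\Lambda_2$ below, do not depend on $J$ or $n$.

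The matrix $M$ need not be positive semidefinite, because of the trivial eigenvalue of $G$. We show that this is the only obstruction, starting with a single cluster. Let $L=2jK$ with $1\le j\le J$. The \emph{clusters} of a set are its components when points at distance at most $L$ are joined. Let $\mathcal C$ be the family of subsets of $W$ of size at most $D$ that have exactly one cluster. Let $N$ be the submatrix of $M$ indexed by $\mathcal C$, and define a symmetric matrix $P$ on $\mathcal C$ by
\[
\ip f{Pf}=\frac1n\sum_\alpha\Big(\sum_{C\in\mathcal C,\ C\sim\alpha}f(C)\Big)^2.
\]
By Cauchy--Schwarz, $0\le P\le I$.

\begin{lem}\label{l:cluster}
With $\Lambda_1=D^2(\Lambda+2)$, a.a.s.\ $N+\Lambda_1P\ge cI$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the finite family of subsets of $T$ of size at most $D$ that contain $o$ and have one cluster. For $g\in\Gamma$ and $B,B'\in\mathcal B$ put
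\[
a(g)_{B,B'}=(M_\kappa-2cI)(B,gB').
\]
This is finitely supported in $g$. By invariance, the quadratic form of $A_\infty$ at a finitely supported $F$ equals that of $M_\kappa-2cI$ at the function $C\mapsto\sum_{gB=C}F(g,B)$. So $A_\infty\ge0$ by Proposition~\ref{p:tree}(c).

Given $f$ on $\mathcal C$, put $F(v,B)=f(vB)/|B|$ if $vB\in\mathcal C$, and $F(v,B)=0$ otherwise. Each $C\in\mathcal C$ equals $vB$ for exactly $|C|$ pairs $(v,B)$. Moreover, $M(C,C')$ depends only on the values of $\kappa_0$ on subsets of $C\cup C'$. If $C$ and $C'$ are within distance $K$, this union lifts isometrically to $T$. Hence
\[
\|F\|\le\|f\|,\qquad \ip F{A_nF}=\ip f{(N-2cI)f}.
\]
Split $F$ into its mean $\bar F\in\real^{\mathcal B}$ and a part of mean zero. The operator $A_n$ respects this splitting. By Theorem~\ref{t:BC}, a.a.s.\ the second part contributes at least $-c\|f\|^2$, for every $f$. The matrix $\sum_ga(g)$ is symmetric with absolute row sums at most $D(\Lambda+2)$, so the first part contributes at least $-D(\Lambda+2)n|\bar F|^2$.

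Let $B$ have shape $\alpha$, and let $s\le|B|$ be the order of its stabilizer in $\Gamma$. Then
\[
\bar F(B)=\frac{s}{n|B|}\sum_{C\sim\alpha}f(C).
\]
At most $D$ members of $\mathcal B$ have a given shape, so $n|\bar F|^2\le D\ip f{Pf}$. The lemma follows.
\end{proof}

Let $\mathcal A$ be the finite set of shapes with at most $D$ points and diameter at most $2DJK$. It includes the shapes of all the clusters just considered. For $\alpha\in\mathcal A$ define
\[
(a_\alpha\psi)(S)=\frac1{\sqrt n}\sum_{C\sim\alpha,\ C\cap S=\emptyset}\psi(S\cup C).
\]
A set of size at most $D$ can be written as a disjoint union $S\cup C$ in at most $2^D$ ways. So by Cauchy--Schwarz,
\begin{equation}\label{abound}
\sum_{\alpha\in\mathcal A}\|a_\alpha\psi\|^2\le2^D\|\psi\|^2.
\end{equation}

\begin{prop}\label{p:main}
There is a constant $\Lambda_2$ such that, if $J$ is large enough, then a.a.s.\ every $\psi$ satisfies
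\[
\ip\psi{M\psi}\ge\frac{c^D}2\|\psi\|^2-3\Lambda_2\sum_{\alpha\in\mathcal A}\|a_\alpha\psi\|^2.
\]
\end{prop}

\begin{proof}
Assume that Lemma~\ref{l:cluster} holds for all $J$ values of $L$. Call a set \emph{separated} at scale $L$ if no two of its points have distance in $(L,L+2K]$. These $J$ intervals are disjoint, so a set of size at most $D$ fails to be separated at no more than $D^2$ scales. Given $\psi$, we can therefore choose $L$ so that the restriction $\psi'$ of $\psi$ to the separated sets satisfies
\begin{equation}\label{pigeon}
\|\psi-\psi'\|\le\eta\|\psi\|,\qquad\eta=D/\sqrt J.
\end{equation}

Let $S$ and $S'$ be separated, and consider a nonzero term of $M(S,S')$ in~\eqref{Mdef}. Each block has diameter at most $K$, so it meets exactly one cluster of $S$ and exactly one of $S'$. Suppose two blocks contain points of $S$ at distance at most $L$. Their points in $S'$ are then at distance at most $L+2K$, and hence at most $L$, since $S'$ is separated. The same holds with $S$ and $S'$ exchanged. So the blocks define a bijection between the clusters of $S$ and those of $S'$. It follows that $M(S,S')=0$ if the numbers of clusters differ. If the clusters are $C_1,\dots,C_m$ and $C_1',\dots,C_m'$, then
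\begin{equation}\label{permanent}
M(S,S')=\sum_{\sigma}\prod_{i=1}^mN(C_i,C'_{\sigma(i)}),
\end{equation}
summed over the permutations $\sigma$ of $\{1,\dots,m\}$.

For $0\le m\le D$ define a symmetric function on $\mathcal C^m$ by
\[
F_m(C_1,\dots,C_m)=\psi'(C_1\cup\dots\cup C_m)/\sqrt{m!}
\]
if the $C_i$ are at pairwise distances greater than $L$, and $F_m=0$ otherwise. Then~\eqref{permanent} gives
\[
\ip{\psi'}{M\psi'}=\sum_m\ip{F_m}{N^{\otimes m}F_m},\qquad\|\psi'\|^2=\sum_m\|F_m\|^2.
\]
Put $N'=N+\Lambda_1P$. Then $(N')^{\otimes m}\ge c^DI$ by Lemma~\ref{l:cluster}, and
\[
(N')^{\otimes m}-N^{\otimes m}=\Lambda_1\sum_{i=1}^mN^{\otimes(i-1)}\otimes P\otimes(N')^{\otimes(m-i)}.
\]
Since $P\ge0$, we have $P\otimes X\le\|X\|\,P\otimes I$ for every symmetric $X$. With $\Lambda_2=(\Lambda+\Lambda_1)^D$, the symmetry of $F_m$ now yields
\begin{equation}\label{tensor}
\ip{\psi'}{M\psi'}\ge c^D\|\psi'\|^2-\Lambda_2\sum_{m\ge1}m\ip{F_m}{(P\otimes I)F_m}.
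\end{equation}

Define $b_\alpha$ like $a_\alpha$, but summing only over $C$ with $\dist(C,S)>L$. A set $S$ with $m-1$ clusters has $(m-1)!$ orderings of them. So the last sum in~\eqref{tensor} equals $\sum_\alpha\|b_\alpha\psi'\|^2$, taken over the shapes of members of $\mathcal C$. For fixed $J$, the matrix $a_\alpha-b_\alpha$ has a bounded number of nonzero entries in each row and column, each equal to $n^{-1/2}$. Its norm is therefore $O(n^{-1/2})$. By~\eqref{abound} and~\eqref{pigeon},
\[
\sum_\alpha\|b_\alpha\psi'\|^2\le3\sum_{\alpha\in\mathcal A}\|a_\alpha\psi\|^2+\big(3\cdot2^D\eta^2+o(1)\big)\|\psi\|^2.
\]
Finally, $\ip\psi{M\psi}\ge\ip{\psi'}{M\psi'}-2\Lambda\eta\|\psi\|^2$ and $\|\psi'\|^2\ge(1-\eta^2)\|\psi\|^2$. As $c$, $\Lambda$ and $\Lambda_2$ do not depend on $J$, the result follows by making $\eta$ small.
\end{proof}

The error terms $a_\alpha\psi$ are derivatives with respect to the cumulants. We remove them by averaging.

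\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $D_0\ge1$ be the degree of the refutations to be excluded. Let $D$ be $D_0$ plus the sum over $i$ of the number of coordinates on which $h_i$ depends. Apply Proposition~\ref{p:tree} with this $D$, and put $m_i=L_\kappa(h_i)>0$. Fix $J$ as in Proposition~\ref{p:main}. Assume that its conclusion holds and that $|V\setminus W|\le\log n$. From now on constants may depend on $J$. Substitute $x_v=0$ for $v\notin W$, which preserves any identity of the form~\eqref{refute}.

Put $\delta=n^{-1/4}$, and let $\theta$ be uniform in $[-\delta,\delta]^{\mathcal A}$. Define $\kappa_\theta(C)=\kappa_0(C)+\theta_\alpha$ if $C\sim\alpha\in\mathcal A$, and $\kappa_\theta(C)=\kappa_0(C)$ for all other $C$. Write $L_\theta$, $M_\theta$ and $\psi_p^\theta$ for the associated objects, and define the linear functional
\[
\pE(p)=\E_\theta L_\theta(p).
\]
Clearly $\pE(1)=1$.

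We first show that $\pE$ is positive. By Lemma~\ref{l:repeat}, each row of $M_\theta-M$ has a bounded number of nonzero entries, each $O(\delta)$. So $\|M_\theta-M\|=O(\delta)$. Let $p$ have degree at most $D$. By~\eqref{Ldef}, $\psi_p^\theta$ is a polynomial in $\theta$ of degree at most $D$, and
\[
\frac{\partial\psi_p^\theta}{\partial\theta_\alpha}=\sqrt n\,a_\alpha\psi_p^\theta.
\]
A real polynomial $f$ of degree at most $D$ satisfies $\int_{-\delta}^\delta(f')^2\le C_D\delta^{-2}\int_{-\delta}^\delta f^2$, by scaling and finite dimensionality. Therefore
\[
\E_\theta\|a_\alpha\psi_p^\theta\|^2\le C_Dn^{-1/2}\,\E_\theta\|\psi_p^\theta\|^2.
\]
By Lemma~\ref{l:diagram} and Proposition~\ref{p:main}, for large $n$,
\begin{equation}\label{positive}
\pE(p^2)=\E_\theta\ip{\psi_p^\theta}{M_\theta\psi_p^\theta}\ge\frac{c^D}4\,\E_\theta\|\psi_p^\theta\|^2.
\end{equation}
Thus $\pE(pp')$ is an inner product on polynomials of degree at most $D$. Write $\|p\|_*$ for its norm.

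We turn to the constraints. Let $p,p'$ have degree at most $D$, and apply Lemma~\ref{l:diagram} to the three factors $p$, $p'$ and $h_{i,v}$. The terms with $S_3=\emptyset$ sum to $L_\theta(pp')L_\theta(h_{i,v})$. In every other nonzero term, $S_1\cup S_2$ has a point within a bounded distance of $v$. Also, each point of $S_1$ is within a bounded distance of $S_2\cup\{v\}$, and vice versa. So these terms form a bilinear form in $\psi_p^\theta$ and $\psi_{p'}^\theta$ with bounded absolute row and column sums. Let $\chi_v$ denote restriction to the sets that have a point within the above distance of $v$. Then
\[
|L_\theta(pp'h_{i,v})-L_\theta(pp')L_\theta(h_{i,v})|
\le C\big(\|\chi_v\psi_p^\theta\|\,\|\psi_{p'}^\theta\|+\|\psi_p^\theta\|\,\|\chi_v\psi_{p'}^\theta\|\big).
\]
Since $\sum_v\|\chi_v\psi\|^2=O(\|\psi\|^2)$, the average of the right side over $v$ is $O(n^{-1/2})\|\psi_p^\theta\|\,\|\psi_{p'}^\theta\|$. Moreover, $L_\theta(h_{i,v})$ is bounded, and equals $m_i+O(\delta)$ for all but $O(\log n)$ vertices $v$.

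Put $g_i=(\sum_vh_{i,v}-t_i)/n$. Averaging over $v$ and $\theta$, and using $\|M_\theta\|=O(1)$ and~\eqref{positive}, we obtain
\begin{equation}\label{constraint}
|\pE(pp'g_i)-m_i\pE(pp')|\le o(1)\|p\|_*\|p'\|_*,
\end{equation}
uniformly in $p$ and $p'$. If $g_ip$ also has degree at most $D$, the choice $p'=g_ip$ gives $\|g_ip\|_*=O(\|p\|_*)$. Now let $p$ have degree at most $D_0$. By the choice of $D$, we can use~\eqref{constraint} to remove one factor at a time, and find that
\[
\pE\Big(p^2\prod_{i\in I}g_i\Big)=\Big(\prod_{i\in I}m_i+o(1)\Big)\pE(p^2)\ge0
\]
for every $I$. So $\pE$ is nonnegative on the right side of~\eqref{refute}, while it gives $-1$ on the left. There is no refutation of degree $D_0$.
\end{proof}

\section{Bounds for the certifiable isoperimetric numbers}\label{s:iso}

The lower bounds are the classical spectral arguments, written as certificates.

\begin{lem}\label{l:spectral}
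Put $\gamma=4(d-1)/d^2$. For $0<u\le1/2$,
\[
c_{E,u}(d)\ge(1-u)(d-2q),\qquad c_{V,u}(d)\ge\frac1{\gamma+(1-\gamma)u}-1.
\]
\end{lem}

\begin{proof}
Let $\mathcal K$ be the cone of right sides of~\eqref{refute} for the system~\eqref{system} or its vertex version, with $D=d+1$. Suppose $|\partial U|-\ell'|U|\in\mathcal K$ for some $\ell'>\ell$. Adding $\ell|U|-|\partial U|$ and $(\ell'-\ell)(|U|-1)$ gives a negative constant, and hence a certificate. Note that $u|U|-|U|^2/n\in\mathcal K$, since $|U|=\sum_vx_v^2$.

Let $Z$ be the adjacency matrix, and let $\lambda<d$ bound the moduli of its nontrivial eigenvalues. Then $|\partial_EU|-(d-\lambda)(|U|-|U|^2/n)$ is a positive semidefinite quadratic form in $x$. So $|\partial_EU|-(1-u)(d-\lambda)|U|\in\mathcal K$.

Likewise, with $1/t=\lambda^2/d^2+(1-\lambda^2/d^2)u$, we have $|U|/t-\|Zx\|^2/d^2\in\mathcal K$. Let $y_v$ be the indicator that $v\in U\cup\partial_VU$. As $y_v(Zx)_v=(Zx)_v$,
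\[
|\partial_VU|-(t-1)|U|=\sum_v\Big(y_v-\frac td(Zx)_v\Big)^2+t^2\Big(\frac{|U|}t-\frac{\|Zx\|^2}{d^2}\Big)\in\mathcal K.
\]
By Friedman's theorem, a.a.s.\ we can take $\lambda$ arbitrarily close to $2q$.
\end{proof}

For the upper bounds, let $U$ be a random subset of $T$ obtained by applying a $\{0,1\}$-valued local function $y$ to a quiet process at every vertex. Its \emph{density} is ${\mathbf P}(o\in U)$. Its \emph{edge ratio} is the expected number of neighbours of $o$ outside $U$, given $o\in U$. Its \emph{vertex ratio} is ${\mathbf P}(o\in\partial_VU)/{\mathbf P}(o\in U)$.

\begin{lem}\label{l:ratio}
Suppose $U$ has density in $(0,u)$ and edge ratio less than $\ell$. Then for every $D$, a.a.s.\ $i_{E,u}(\Gnd)>\ell$ has no certificate of degree $D$. The same holds for the vertex ratio and $i_{V,u}$.
\end{lem}

\begin{proof}
Substitute $y_v(x)$ for $x_v$ in a certificate. This multiplies its degree by at most a constant, and turns~\eqref{system} into a system to which Theorem~\ref{t:main} applies.
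\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:edge}]
The lower bound is in Lemma~\ref{l:spectral}. For $b=\lceil d/2-q\rceil\ge1$, the matrix
\begin{equation}\label{twotype}
\begin{pmatrix}d-b&b\\b&d-b\end{pmatrix}
\end{equation}
has second eigenvalue $d-2b\in(2q-2,2q]$, so it is Ramanujan. The first type has density $1/2$ and edge ratio $b$. A slight thinning makes the density less than $1/2$, and changes the ratio as little as we wish. By Lemmas~\ref{l:equitable} and~\ref{l:ratio}, $c_E(d)\le b$.

For large $d$ we reduce the rounding error by using more types. Put $m=\lfloor q\rfloor$, let $\bar b$ be the least multiple of $1/m$ that is at least $d/2-q+1/q$, and now put $b=\lfloor\bar b\rfloor$. Choose $b_1,\dots,b_m\in\{b,b+1\}$ with mean $\bar b$. Let $\mathbf J$ be the $m\times m$ matrix of ones, let $\beta=\lfloor b/m\rfloor$ and $\beta'=\lfloor(d-b-1)/m\rfloor\ge\beta$, and put
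\[
A=\begin{pmatrix}X&Y\\Y&X\end{pmatrix},\qquad
\begin{aligned}
X&=\beta'\mathbf J+\diag(d-b_i-\beta'm),\\
Y&=\beta\mathbf J+\diag(b_i-\beta m).
\end{aligned}
\]
Both diagonal matrices have entries in $[0,m]$. The matrix $A$ is symmetric with row sums $d$, and its eigenvalues are those of $X+Y$ and $X-Y$. The eigenvalues of $X+Y$ other than $d$ lie in $[0,2m]$. Those of $X-Y$ lie in $[-m,m]$, apart from the largest, $\xi$ say.

The row sums of $X-Y$ have mean $s=d-2\bar b$ and variance at most $1$. The matrix $(X-Y-\xi I)(X-Y-mI)$ is positive semidefinite, and evaluating its form at the constant vector gives $1+(s-\xi)(s-m)\ge0$. Now $s\le2q-2/q$, and $s-m\ge q/2$ for large $d$. So $\xi\le s+1/(s-m)\le2q$, and $A$ is Ramanujan. The first $m$ types have density $1/2$ and edge ratio $\bar b=d/2-q+O(1/q)$. Thinning as before completes the proof.
\end{proof}

\begin{table}[!h]\footnotesize
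\centering
\caption{The bounds of Theorem~\ref{t:edge} for $c_E(d)$, and the first moment bounds for $i_E(d)$ from~\cite{KW14}.}
\label{table}
\begin{tabular}{c|cccc}
\toprule
$d$ & 10 & 25 & 50 & 100\\
\midrule
$c_E(d)\ge$ & 2 & 7.601 & 18 & 40.050\\
$c_E(d)\le$ & 2 & 8 & 18 & 41\\
$i_E(d)\ge$ & 2.430 & 8.376 & 19.140 & 41.693\\
\bottomrule
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem~\ref{t:vertex}]
Lemma~\ref{l:spectral} gives $c_V(d)\ge1-8/d+O(d^{-2})$. For the upper bound let $d$ be large, put $a=\lfloor(d-1)/2\rfloor$, and take
\[
A=\begin{pmatrix}a&d-a&0\\a-8&d-a&8\\0&d&0\end{pmatrix}.
\]
Its trace is $d$ and its determinant is $-8ad$, so its eigenvalues are $d$ and $\pm\sqrt{8a}$. Being tridiagonal, it is reversible, and so it is Ramanujan. We have $\pi_1/\pi_2=(a-8)/(d-a)\le1$ and $\pi_3/\pi_2=8/d$. Hence $\pi_1$ and $\pi_2$ are $1/2+O(1/d)$, while
\[
\pi_3=4/d+O(d^{-2}),\qquad\pi_1\le(1-\pi_3)/2.
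\]

Keep each vertex of type 3 independently with probability $p$. The set $X$ of kept vertices is a quiet process. Let $U$ consist of the vertices that are neither in $X$ nor adjacent to it. The density $w(p)$ of $U$ is continuous, with $w(0)=1$ and $w(1)=\pi_1$. Choose $p$ so that $w(p)=1/2-d^{-2}$. Since $w(p)\ge\pi_1+\pi_2(1-p)^8$, we have $1-p=O(d^{-1/8})$. The set $\partial_VU$ is disjoint from both $U$ and $X$. So the vertex ratio is at most
\[
\frac{1-w(p)-p\pi_3}{w(p)}=1-8/d+O(d^{-9/8}),
\]
and Lemma~\ref{l:ratio} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
As in Kahale's example, we attach trees to a small set that expands badly. Use types $0,\dots,k$ and a tridiagonal matrix with $A_{i,i-1}=1$ for $2\le i\le k$, $A_{i,i+1}=d-1$ for $2\le i<k$, and $A_{kk}=d-1$. With $m=1+\lfloor q\rfloor$, its remaining nonzero entries are chosen in one of two ways:
\begin{itemize}
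\item[(i)] $A_{00}=m$, $A_{01}=d-m$, $A_{10}=1$, $A_{12}=d-1$;
\item[(ii)] $A_{01}=d$, $A_{10}=2$, $A_{12}=d-2$.
\end{itemize}
Let $A^\circ$ be $A$ with $A_{kk}$ replaced by $0$. Put $f_i=q^{-i}$ for $i\ge1$, with $f_0=1$ in case (i) and $f_0=d/(2q^2)$ in case (ii). Checking each row gives $A^\circ f\le2qf$, so $A^\circ$ has spectral radius at most $2q$. Both matrices are self-adjoint on $\ell^2(\pi)$, and $A-A^\circ$ is positive semidefinite of rank one. By interlacing, $A$ is Ramanujan. Also $\pi_0+\pi_1<u$ for large $k$.

In case (i), type 0 has edge ratio $d-1-\lfloor q\rfloor$. In case (ii), type 0 has vertex ratio $\pi_1/\pi_0=d/2$, and types 0 and 1 together have edge ratio
\[
\frac{(d-2)\pi_1}{\pi_0+\pi_1}=\frac{d(d-2)}{d+2}.
\]
In both edge examples each boundary vertex has just one neighbour in the set, so the vertex ratio equals the edge ratio. Lemma~\ref{l:ratio} gives all the stated bounds.
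\end{proof}

\section{A note on cuts and independent sets}\label{s:note}

Theorem~\ref{t:main} also applies to the two problems studied in~\cite{MRX20,KPX24,Xu25}. The least eigenvalue of $\Gnd$ a.a.s.\ bounds every cut by $(d/2+q+o(1))n/2$ edges, and every independent set by $(2q/(d+2q)+o(1))n$ vertices. Up to rounding, no constant degree does better.

\begin{cor}\label{c:cuts}
Fix $d\ge3$, $D$ and $\eps>0$, and put $k=\lfloor2q\rfloor$. The following hold a.a.s.\ in $\Gnd$.
\begin{itemize}
\item[(a)] The inequality $|\partial_EU|\ge(\lfloor d/2+q\rfloor-\eps)n/2$ has no refutation of degree $D$.
\item[(b)] The inequality $|U|\ge(k/(d+k)-\eps)n$ has no refutation of degree $D$, even if~\eqref{refute} is required to hold only for independent sets.
\end{itemize}
\end{cor}

\begin{proof}
For (a), exchange the columns of~\eqref{twotype}. The result is Ramanujan, and its first type has density $1/2$ and edge ratio $d-b=\lfloor d/2+q\rfloor$. Apply Theorem~\ref{t:main}.

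For (b), the matrix with rows $(0,d)$ and $(k,d-k)$ has second eigenvalue $-k$, so it is Ramanujan. Its first type is an independent set of density $k/(d+k)$. Put $y_v=x_v\prod_w(1-x_w)$, the product being over the neighbours of $v$. Then $y$ is always an independent set, and $y=x$ when $x$ is one. Substituting $y$ for $x$ in the supposed identity gives a refutation on the whole cube, of degree $(d+1)D$, contrary to Theorem~\ref{t:main}.
\end{proof}

Our results concern sums of squares of constant degree. They do not exclude all polynomial time algorithms, and the argument gives no useful rate at which $D$ may grow with $n$. It is natural to expect that Theorem~\ref{t:main} holds for $D$ up to a small power of $n$. The exact values of $c_E(d)$ and $c_V(d)$ for small $d$, such as $d=3$, also remain open.

\end{document}
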